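# Embeddings of smooth affine surfaces over the algebraic numbers in four-space

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove four results on smooth affine surfaces over $\overline{\mathbb Q}$: (1) such a surface has a closed embedding in $\mathbb A^4$ if and only if its Segre class $c_1^2-c_2$ vanishes in the Chow group of zero-cycles; (2) in particular, a surface with trivial tangent bundle can be defined by two equations in four variables; (3) the Bloch–Beilinson conjecture for these surfaces is equivalent to the statement that all of them embed in $\mathbb A^4$; (4) every finite étale algebra over such a surface is generated by two elements.

## 1. Introduction

A smooth affine variety $X$ of dimension $n$ over an algebraically closed field has a closed embedding in $\mathbb A^{2n+1}$ [Ho, Ka, Sr1]. For differentiable manifolds, Whitney lowered the corresponding bound to $2n$. Bloch, Murthy and Szpiro [BMS] showed that this improvement fails for affine varieties. An embedding in $\mathbb A^{2n}$ forces the top Segre class of $X$ to vanish in $CH_0(X)$, and in every dimension there are examples where it does not vanish. Whether this is the only obstruction for $n\ge2$ is a question associated with Murthy and, for trivial tangent bundle, with Nori. For the background see [BMS, Mu, Sr2].

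The linear version of the question is understood: the Segre class vanishes exactly when $\Omega^1_X$ is generated by $2n-1$ elements [BMS, Mu]. More recent work [FvS] extends the general embedding theorem and the obstruction to other targets. As far as we know, the sufficiency of the Segre condition was open for surfaces over every algebraically closed field of characteristic zero, even when the tangent bundle is trivial.

In this article we prove it for surfaces over $\overline{\mathbb Q}$, cf. (4.1.1).

First we construct a finite map $X\to\mathbb A^2$ with cyclic module of relative differentials, cf. (3.1.2). We replace generating forms by exact ones, one at a time. This idea is the removal of singularities of Gromov and Eliashberg [GE], and the additional work is to make the map finite. Completing a fixed finite map to an embedding is also the strategy of [EG, FvS].

The secants of the fibres of this map define a line bundle on a relative Hilbert scheme. The torsion theorem for zero-cycles shows that two sections generate it, cf. (4.2.2). The main step, (4.3.1), replaces these sections by sections coming from functions on $X$. Interpolation alone cannot do this, since a general surface in three-space has triple points. We confine all possible triple points to a curve chosen in advance. What remains is an obstruction in $K_1$ of a singular curve, and it vanishes because $K_2(\overline{\mathbb Q})=0$.

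This is the only step where the ground field matters. The result therefore covers complex surfaces defined over number fields. We do not settle the question for the other complex surfaces.

Section 5 contains the consequences for zero-cycles and for étale algebras.

## 2. Notations and motivations

### 2.1. Affine surfaces

Throughout, $k=\overline{\mathbb Q}$, and points are closed points. If $M$ is an $R$-module and $b\in\operatorname{Spec}R$, then $M_b$ denotes the *fibre* $M\otimes_Rk(b)$. For a smooth affine surface $X$ we put
$$s_2(X)=c_1(T_X)^2-c_2(T_X)\in CH_0(X).$$
This is the codimension two part of $c(T_X)^{-1}$.

**(2.1.1)** We use the following known results. In (a)–(c), $S$ is a reduced affine algebra of dimension two over an algebraically closed field.

(a) A projective $S$-module of rank $\ge3$ has a free summand of rank one (Serre). Stably isomorphic projective $S$-modules of rank $\geq2$ are isomorphic (Bass for rank $\ge3$, and [MS, Su] for rank two).

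(b) If $S$ is smooth, a projective module of rank two with $c_2=0$ has a free summand of rank one [MS].

(c) The subgroup $F^2K_0(S)\subset K_0(S)$ generated by the residue fields of smooth points is torsion-free. If $S$ is smooth, $CH_0(\operatorname{Spec}S)$ is torsion-free. See [Ro, Le] and [Kr, Theorem 1.3 and Corollary 1.5].

(d) $K_2(k[\epsilon]/\epsilon^n)=0$ for all $n\ge1$. Indeed, $K_2(k)$ is torsion [Ga] and uniquely divisible [BT]. The remaining summand is a sum of copies of $\Omega^1_{k/\mathbb Z}=0$ [Gr].

(e) If $O'\subset O$ are commutative rings with a common ideal $J$, there is an exact sequence [Sw, GW]
$$J/J^2\otimes_O\Omega_{O/O'}\longrightarrow K_1(O',J)\longrightarrow K_1(O,J)\longrightarrow0 .$$

**(2.1.2)** Our general position arguments use the following count. Let $V$ be an affine space, $T$ a variety, and $W\subset V\times T$ a closed subset whose fibres over $T$ have codimension $\ge c$ in $V$. Then the fibre of $W$ over a general point of $V$ has dimension $\le\dim T-c$. It is empty if this number is negative.

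A *general element* of a finitely generated $R$-module $M$ means a general element of a finite-dimensional $k$-subspace which generates $M$. Such a subspace maps onto every fibre $M_b$.

Three problems motivate what follows.

### 2.2. First motivation: the Segre obstruction

Let $i:X\hookrightarrow\mathbb A^4$ be a closed embedding of a smooth surface, with normal bundle $\mathcal N$. Then $c(\mathcal N)=c(T_X)^{-1}$. Since $CH^2(\mathbb A^4)=0$, the self-intersection formula gives
$$s_2(X)=c_2(\mathcal N)=i^*i_*[X]=0. \tag{2.2.1}$$
This is the obstruction of [BMS]. The problem is the converse: *does $s_2(X)=0$ imply that $X$ embeds in $\mathbb A^4$?*

### 2.3. Second motivation: the Bloch–Beilinson conjecture

In its affine form, this conjecture for surfaces says that $CH_0(X)=0$ for every smooth affine surface over $\overline{\mathbb Q}$, cf. [Kr, §1]. It predicts that the obstruction (2.2.1) never occurs over this field. *Does it imply that every smooth two-dimensional $\overline{\mathbb Q}$-domain has four generators?*

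### 2.4. Third motivation: generators of étale algebras

First and Reichstein [FR] proved that a finite étale algebra over an $n$-dimensional affine algebra over an infinite field has $n+1$ generators. Shukla and Williams [SW] showed that this is sharp over $\mathbb R$, and raised the problem of sharpness over algebraically closed fields. For surfaces the question is: *do two generators suffice?*

## 3. General results

### 3.1. Simple covers

The results of this section hold over any algebraically closed field of characteristic zero.

**Definition 3.1.1.** Let $B=\operatorname{Spec}R$ be a smooth connected affine surface. An $R$-algebra $A$, locally free of finite rank $d$, is a *simple cover* if:

- every fibre $A_b$ is generated by one element;
- the general fibre is $k^d$;
- outside a finite set of points, every fibre is $k^d$ or $k[\epsilon]/(\epsilon^2)\times k^{d-2}$.

We write $\Lambda_0\subsetneq B$ for the closed set where $A$ is not étale. We write $\Sigma\subset\Lambda_0$ for the finite set where the fibre is of neither of these two types.

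**Proposition 3.1.2.** *Let $X=\operatorname{Spec}A$ be a smooth connected affine surface such that $\Omega=\Omega_{A/k}$ is generated by three elements. Then there are $u,v\in A$ such that $A$ is a simple cover of the polynomial ring $R=k[u,v]$ and $\Omega_{A/R}$ is a cyclic $A$-module.*

The proof is given in (3.3).

### 3.2. Replacing a form by an exact one

Suppose that $\omega,\eta_1,\eta_2$ generate $\Omega$ and that $\eta_1\wedge\eta_2\ne0$. Let $E$ be the reduced zero curve of $\eta_1\wedge\eta_2$, possibly empty, and let $I$ be its ideal. The module $\Omega|_E/\langle\eta_1,\eta_2\rangle$ is generated by $\omega$ and has one-dimensional fibres, so it is free over $A/I$. The congruence $da\equiv\xi(a)\,\omega$ defines a derivation
$$\xi:A\longrightarrow A/I$$
whose values generate the unit ideal. If $\xi(a)=1$, then $da,\eta_1,\eta_2$ generate $\Omega$.

**Lemma 3.2.1.** *Assume that $\eta_1$ restricts to a nonzero form on every component of $E$. Then $\xi$ is surjective, and $A$ is integral over the subalgebra $\ker\xi$.*

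*Proof.* The restriction $\xi|_I$ is $A$-linear, so $\xi(I)$ is an ideal of $A/I$. At a general point of any component of $E$, the form $\eta_1$ and the differential of a local equation of $E$ are independent. Hence $\xi(I)$ has a finite zero set $F\subset E$. Let $\mathfrak m\subset A$ be the ideal of $F$. Choose $n$ so that the image of $\mathfrak m^n$ in $A/I$ lies in $\xi(I)$.

Since $\Omega$ is projective, $\xi$ lifts to a vector field $\tilde\xi$ on $X$. It does not vanish on $E$. At each point of $F$ it is a partial derivative in suitable formal coordinates, so it is surjective on the completed local ring. By the Chinese remainder theorem, for every $c\in A$ there is $a\in A$ with $\tilde\xi(a)\equiv c \pmod{\mathfrak m^n}$. The error lies in $\xi(I)$, so $\xi$ is surjective.

Now let $a\in A$. Choose a nonconstant monic polynomial $P$ over $k$ with $P(a)\in\mathfrak m^{n+1}$. Then $\xi(P(a))=\xi(e)$ for some $e\in I$. Both $w=P(a)-e$ and $e^2$ lie in $\ker\xi$, and $(P(a)-w)^2=e^2$ is an integral equation for $a$. ∎

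### 3.3. Proof of Proposition (3.1.2)

We test finiteness on *arcs*, that is, $k$-homomorphisms $A\to k((s))$. Write $\nu$ for the order along an arc. A function $a$ is *bounded* if $\nu(a)\geq0$, and the arc is *unbounded* if some function is not bounded. By the valuative criterion, a tuple of functions is finite on a closed subset if every unbounded arc in that subset makes one of them unbounded.

Suppose that $A$ is finite over $k[x,y]$. Along an unbounded arc, $\mu=\min(\nu(x),\nu(y))$ is negative. An integral equation for $a\in A$ gives an integer $m\geq1$, independent of the arc, with
$$\nu(a)\ge m\mu. \tag{3.3.1}$$
One $m$ serves for all elements of a finite-dimensional subspace of $A$.

*Choice of the forms.* Let $\omega_1,\omega_2,\omega_3$ generate $\Omega$. After a general constant linear change, $\omega_2$ has finitely many zeros. These are the common zeros of $\beta_1=\omega_2\wedge\omega_1$ and $\beta_3=\omega_2\wedge\omega_3$.

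Replace $\omega_3$ by $\omega_3+h\omega_1$, where $h$ is a general affine-linear function in some embedding of $X$. Away from the zeros of $\omega_2$, the zero set of the new $\omega_2\wedge\omega_3$ lies in $\{\beta_1\neq0\}$, where it is defined by $e=\beta_3/\beta_1+h$. At a point of this open set, $e=0$ and $de\wedge\omega_2=0$ are two independent conditions on $h$. By (2.1.2), they hold together at only finitely many points.

Thus $\omega_2\wedge\omega_3\neq0$, and $\omega_2$ restricts nontrivially to every component of its zero curve $E$. Apply (3.2.1) to $(\omega,\eta_1,\eta_2)=(\omega_1,\omega_2,\omega_3)$. We obtain $u_0$ with $\xi(u_0)=1$. By Noether normalization we also obtain $x,y\in\ker\xi$ such that $A$ is finite over $k[x,y]$.

*Choice of $u$.* Let $\theta$ be a nonzero rational vector field with $\omega_3(\theta)=0$. The functions $\theta x$ and $\theta y$ are not both zero. After adding constants to $x$ and $y$, we may therefore assume that $t=y/x$ satisfies $\theta t\ne0$. Rescale $\theta$ so that $\theta t=1$.

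Choose a nonzero $q\in k[x,y]$ which vanishes on $E$ and for which $\theta_0=q\theta$ is regular. Let $q_{\rm top}$ be its homogeneous part of highest degree. Choose $m$ so that (3.3.1) holds for $u_0$, $\theta_0u_0$ and $\theta_0x$. Fix $N>2m$ and distinct $\lambda_1,\dots,\lambda_N\in k$ with $q_{\rm top}(1,\lambda_i)\neq0$. Put $p(t)=\prod(t-\lambda_i)$ and
$$u=u_0+\prod_i(y-\lambda_ix)=u_0+x^Np(t).$$
Then $\xi(u)=1$, so $du,\omega_2,\omega_3$ generate $\Omega$.

The map $(u,x)$ is finite. Indeed, along an unbounded arc on which $x$ is bounded, we have $\mu=\nu(y)$ and $\nu(u)=N\mu<0$.

We claim that $u$ is finite on $E'=\{du\wedge\omega_3=0\}$. Take an unbounded arc on which $u$ is bounded. Then $\prod(y-\lambda_ix)$ has order $\ge m\mu>N\mu$, so one of its factors has order $>\mu$. Hence $\nu(x)=\mu$ and $t$ tends to some $\lambda_i$. It follows that $\nu(p'(t))=0$ and $\nu(q)=\mu\deg q\le0$. Consider
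$$\theta_0u=q\,x^Np'(t)+N\,x^Np(t)\,\frac{\theta_0x}{x}+\theta_0u_0 .$$
The first term has order $\le N\mu$, and the other two have order $\ge2m\mu$. So $\theta_0u\ne0$ along the arc. Also $q\ne0$, so the arc does not lie in $E$, and $\omega_3\neq0$ along it. Since $\omega_3(\theta_0)=0$, the forms $du$ and $\omega_3$ are independent along the arc. The arc does not lie in $E'$, which proves the claim.

In particular, $du\wedge\omega_3\neq0$, and $du$ restricts nontrivially to every component of $E'$. The zeros of $du$ lie on $E'$, so there are finitely many.

*Choice of $v$.* Let $I'$ be the ideal of the reduced curve $E'$. Apply (3.2.1) to $(\omega_2,du,\omega_3)$. The associated derivation kills $I'^2$. So there is $v_0$ such that $du,dv,\omega_3$ generate $\Omega$ for every $v\in v_0+I'^2$.

Since $u$ is finite on $E'$, the ideal $I'$ contains an element $e'\in k[u,x]$ which is monic of positive degree in $x$. The map $(u,e')$ is finite.

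Choose a finite-dimensional subspace $V\subset I'^2$ which maps onto $\mathcal O(Z)$ for every subscheme $Z\subset X\setminus E'$ of length $\le4$. The products of generators of $I'^2$ with polynomials of degree $\le3$ in an embedding of $X$ span such a space. Put
$$v=v_0+(e')^M+w,\qquad w\in V,$$
with $M$ large. By (3.3.1), applied to $(u,e')$, the map $(u,v)$ is finite for every $w$. It is then flat and generically étale. Its module of relative differentials is generated by $\omega_3$. Hence the local factors of each fibre have embedding dimension at most one, and each fibre is generated by one element.

It remains to examine the ramification. At a point of $E'$ where $du\ne0$, the form $\omega_3$ is a multiple of $du$, so $(u,v)$ is étale there. On $X\setminus E'$ the fibres of $u$ are smooth curves. Their divisors $3P$ form a two-dimensional family, and their divisors $2P+2Q$ with $P\ne Q$ form a three-dimensional family. For $v$ to be constant on such a subscheme imposes two, respectively three, independent conditions on $w$. For general $w$ this happens for only finitely many of them.

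Thus all but finitely many fibres of $(u,v)$ have at most one nonreduced point, of length two. The cover is simple. ∎

## 4. The embedding theorem for surfaces over $\overline{\mathbb Q}$

### 4.1. The statement

**Theorem 4.1.1.** *For a smooth connected affine surface $X$ over $\overline{\mathbb Q}$ the following are equivalent:*

1. *$X$ has a closed embedding in $\mathbb A^4$;*
2. *$s_2(X)=0$ in $CH_0(X)$;*
3. *$\Omega^1_X$ is generated by three global sections.*

The implication (1)⇒(2) and the equivalence (2)⇔(3) are known [BMS, Mu]. The new assertion is (3)⇒(1).

**Corollary 4.1.2.** *If $T_X$ is trivial, then $\mathcal O(X)\cong k[x_1,x_2,x_3,x_4]/(F_1,F_2)$ for two polynomials $F_1,F_2$.*

Indeed, $X$ embeds in $\mathbb A^4$, and its normal bundle has trivial determinant. By Serre's construction [Se], its ideal is a quotient of a projective module of rank two. This module is free by the Quillen–Suslin theorem.

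### 4.2. Preparations. The secant bundle of a simple cover

Let $A$ be a simple cover of $R$ of rank $d\geq2$. Let $Y$ be the relative Hilbert scheme of length two subschemes of $\operatorname{Spec}A$ over $B$.

Locally on $B$ we have $A=R[T]/(F)$ with $F$ monic, and $Y$ is the scheme of monic quadratic divisors of $F$. Thus $Y\to B$ is locally a pullback of the multiplication map $\mathbb A^2\times\mathbb A^{d-2}\to\mathbb A^d$ of monic polynomials, which is finite and flat. Hence $Y=\operatorname{Spec}S$, with $S$ locally free of rank $\binom d2$ over $R$. It is étale outside $\Lambda_0$, so $S$ is reduced.

Let $U$ be the universal rank two quotient of $A\otimes_RS$. We call the invertible $S$-module $L=U/S$ the *secant bundle*. There is a natural $R$-linear map
$$\delta:A\longrightarrow L,$$
whose image generates $L$ over $S$. The section $\delta a$ vanishes at a point of $Y$ exactly when $a$ is constant on the corresponding subscheme.

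**Lemma 4.2.1.** *Two elements $f,f'\in A$ generate $A$ as an $R$-algebra if and only if $\delta f,\delta f'$ generate $L$ as an $S$-module.*

*Proof.* The morphism $\operatorname{Spec}A\to B\times\mathbb A^2$ given by $(f,f')$ is finite. It is a closed embedding exactly when it separates points and tangent vectors. This means that $(f,f')$ is nonconstant on every length two subscheme of every fibre. ∎

In the same way, if $a$ generates the algebra $A_b$, then $\delta a$ generates $L_b$.

**Lemma 4.2.2.** *If $\Omega_{A/R}$ is cyclic, then $L$ is generated by two elements.*

*Proof.* Two general sections of $L$ have a finite reduced scheme of common zeros, contained in the smooth locus of $Y$. Their Koszul complex shows that $\kappa=(1-[L]^{-1})^2$ is a sum of classes of smooth points. Hence $\kappa\in F^2K_0(S)$ and $[L]\kappa=\kappa$.

Identify $L$ with the trace zero part of $U$, so that $U=S\oplus L$. Multiplication gives a map $L^{\otimes2}\to S$. It is an isomorphism outside $\Lambda_0$, hence injective. Let $S'$ be its cokernel, and put $L'=L\otimes_SS'$.

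In $U\otimes_SS'=S'\oplus L'$ the ideal $L'$ has square zero. The two components of the map $A\to S'\oplus L'$ are therefore an $R$-algebra homomorphism and an $R$-derivation. The derivation induces a surjection $\Omega_{A/R}\otimes_AS'\to L'$. Thus the invertible $S'$-module $L'$ is cyclic, and $L'\cong S'$.

In $K_0(S)$ we have $[S']=1-[L]^2$. Consequently
$$0=(1-[L])(1-[L]^2)=(1+[L])[L]^2\kappa=2\kappa .$$
By (2.1.1)(c), $\kappa=0$. So $L\oplus L$ is stably isomorphic to $S\oplus L^{\otimes2}$, and by (2.1.1)(a) it is isomorphic to it. A nowhere vanishing section of $L\oplus L$ is a generating pair for $L$. ∎

### 4.3. The main lemma

Most sections of $L$ do not lie in $\delta(A)$. The next statement says that this does not affect the existence of a generating pair. Its proof occupies §6.

**Lemma 4.3.1.** *Let $A$ be a simple cover of a smooth connected affine surface $\operatorname{Spec}R$ over $\overline{\mathbb Q}$. If its secant bundle is generated by two elements, then $A$ is generated by two elements as an $R$-algebra.*

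### 4.4. Proof of (4.1.1)

Write $X=\operatorname{Spec}A$. The implication (1)⇒(2) is (2.2.1).

Assume (2). By (2.1.1)(a) there is a projective module $Q$ of rank two such that $\Omega\oplus Q$ is stably free. Then $c_2(Q)=s_2(X)=0$, so $Q\cong Q_1\oplus A$ by (2.1.1)(b). The module $\Omega\oplus Q_1$ is stably free of rank three, hence free. This proves (3).

Assume (3), and take $u,v$ from (3.1.2). If $A=k[u,v]$, there is nothing to prove. Otherwise (4.2.2) and (4.3.1) give $f,f'\in A$ with $A=k[u,v,f,f']$. ∎

### 4.5. Remarks

(a) The map $CH_0(X)\to CH_0(X_{\mathbb C})$ is injective, by specialization. Hence (4.1.1) also holds for every smooth connected complex affine surface which can be defined over a number field.

(b) The assumption $k=\overline{\mathbb Q}$ enters only through (2.1.1)(d), in the proof of (6.2.1). The other steps are valid over any algebraically closed field of characteristic zero.

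## 5. Zero-cycles and étale algebras

### 5.1. The Bloch–Beilinson conjecture

The question of (2.3) has a positive answer, and the implication can be reversed.

**Theorem 5.1.1.** *The following statements are equivalent:*

1. *$CH_0(X)=0$ for every smooth connected affine surface $X$ over $\overline{\mathbb Q}$;*
2. *every such surface has a closed embedding in $\mathbb A^4$.*

*Proof.* The implication (1)⇒(2) follows from (4.1.1).

Assume (2), and let $P\in X$. Serre's construction gives a rank two bundle $F$ with trivial determinant and $c_2(F)=[P]$. Let $\rho:\mathbb P(F)\to X$ be the projection and $\zeta=c_1(\mathcal O(1))$. Then $\zeta^2=-\rho^*[P]$ and $c_1(T_\rho)=2\zeta$.

A general section of $\mathcal O(3)$ has a smooth zero surface $X'$. The corresponding section of the rank four bundle $\operatorname{Sym}^3F$ vanishes nowhere. So $X'$ is finite over $X$, and is affine. On $X'$ we have
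$$c(T_{X'})^{-1}=\rho^*c(T_X)^{-1}\cdot\frac{1+3\zeta}{1+2\zeta}=\rho^*c(T_X)^{-1}\cdot(1+\zeta-2\zeta^2).$$
Since $[X']=3\zeta$, $\rho_*\zeta=1$ and $\rho_*\zeta^2=0$, it follows that
$$\rho_*s_2(X')=3s_2(X)+6[P].$$
Apply (2.2.1) to $X$ and to each component of $X'$. We get $6[P]=0$, and hence $[P]=0$ by (2.1.1)(c). ∎

**Example 5.1.2.** The following smooth affine surfaces over $\overline{\mathbb Q}$ embed in $\mathbb A^4$ unconditionally.

(a) Surfaces whose smooth projective model has $p_g=0$ and is not of general type. Here $CH_0(X)=0$ by [BKL]. All rational surfaces are included.

(b) Affine open subsets of abelian surfaces, since their tangent bundle is trivial.

(c) Affine open subsets $X$ of a K3 surface $\bar X$. By [BV], both $c_2(\bar X_{\mathbb C})$ and all products of two divisors are multiples of a single class of degree one. The product of a boundary curve with an ample divisor is a nonzero multiple of this class, and it restricts to zero on $X_{\mathbb C}$. By (2.1.1)(c) and (4.5)(a), $c_2(X)=0$. Also $c_1(X)=0$.

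### 5.2. Étale algebras

**Corollary 5.2.1.** *Let $R$ be the coordinate ring of a smooth connected affine surface over $\overline{\mathbb Q}$. Then every finite étale $R$-algebra is generated by two elements.*

*Proof.* We may assume that the rank is at least two. The algebra is a simple cover with $\Omega_{A/R}=0$, so (4.2.2) and (4.3.1) apply. ∎

No condition on the Chow group of $R$ is needed here.

## 6. The proof of (4.3.1)

We keep the notations of (3.1.1) and (4.2).

### 6.1. Sections in general position

For $\sigma\in L$ and $b\in B$ put
$$\ell_b(\sigma)=\dim_kL_b/S_b\sigma .$$
This is the length of the fibre over $b$ of the zero scheme of $\sigma$. It is upper semicontinuous in families of pairs $(\sigma,b)$. We have $\ell_b(\sigma)\ge j$ exactly when $\sigma$ vanishes in some quotient $S_b$-module of $L_b$ of length $j$.

**Lemma 6.1.1.** *For every $b$, the map $\delta$ sends $A_b$ onto each quotient of $L_b$ of length one. If $b\notin\Sigma$, then $L_b$ has finitely many quotients, and $\delta$ also sends $A_b$ onto each quotient of length two.*

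*Proof.* The first assertion holds because $\delta(A)$ generates $L$.

If $A_b=k^d$, then $S_b=k^{\binom d2}$ and $\delta a=(a_i-a_j)_{i<j}$. Otherwise $A_b=k[\epsilon]\times k^{d-2}$ with $\epsilon^2=0$, and
$$S_b=k\times k[\epsilon]^{d-2}\times k^{\binom{d-2}2}.$$
For $a=(a_0+a'\epsilon,a_1,\dots,a_{d-2})$, in a suitable basis of $L_b$,
$$\delta a=\bigl(a';\ (a_0-a_j+a'\epsilon)_{j\geq1};\ (a_i-a_j)_{1\le i<j}\bigr).$$
In both cases $S_b$ has finitely many ideals. The map from $A_b$ to a quotient of length two is given by two distinct forms among $a'$ and the differences $a_i-a_j$. Any two of these are independent. ∎

**Definition 6.1.2.** Let $\Lambda\subsetneq B$ be a closed set containing $\Lambda_0$. A section $\sigma$ is *$\Lambda$-good* if:

- (i) the closed set $\{b:\ell_b(\sigma)\ge1\}$ is proper and meets $\Lambda$ in finitely many points;
- (ii) the set $\{b:\ell_b(\sigma)\ge2\}$ is finite and disjoint from $\Lambda$;
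- (iii) $\ell_b(\sigma)\le2$ for all $b$.

**Lemma 6.1.3.** *Let $\sigma,\tau\in L$ have finitely many common zeros. Suppose that for each $b$ there is $t\in S$ with $\ell_b(\sigma+t\tau)\le1$. Then, for general $t\in S$, the section $\sigma+t\tau$ is $\Lambda$-good. Its zero scheme is a smooth curve at all points where $Y$ is smooth and $\tau\ne0$.*

The hypothesis at $b$ is automatic if $\sigma,\tau$ generate $L_b$: a general scalar $t$ gives $\ell_b=0$.

*Proof.* Let $\Sigma'$ be the union of $\Sigma$ and the images of the common zeros. On this finite set, a general $t$ gives $\ell_b\le1$, by hypothesis and semicontinuity.

Let $b\notin\Sigma'$, and let $Q$ be a quotient of $L_b$ of length $j$. If $\sigma+t\tau$ vanishes in $Q$ for some $t$, then $\tau$ generates $Q$. So the set of such $t$ is empty or an affine subspace of codimension $j$. There are finitely many $Q$. Hence $\ell_b(\sigma+t\tau)\ge j$ is a condition of codimension $\geq j$.

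Apply (2.1.2) on $B\setminus\Sigma'$ and on $\Lambda\setminus\Sigma'$, for $j=1,2,3$. This gives (i)–(iii). The last assertion is Bertini's theorem. ∎

**Lemma 6.1.4.** *Suppose that $\sigma,\tau$ generate $L$ and that $\tau$ is $\Lambda$-good. Put*
$$\mathcal A=\{a\in A:\delta a\equiv\sigma \bmod S\tau\},\qquad N=\{a\in A:\delta a\in S\tau\}.$$
*Then $\mathcal A$ is a nonempty coset of the $R$-module $N$. Moreover:*

1. *for each $b$ there is $a\in\mathcal A$ with $\ell_b(\delta a)\le1$, and one can achieve $\ell_b(\delta a)=0$ if $\ell_b(\tau)\le1$;*
2. *for general $a\in\mathcal A$, the section $\delta a$ satisfies (6.1.2)(i) and (ii).*

*Proof.* By (6.1.1) and Nakayama's lemma, $A\to L/S\tau$ is surjective. Thus $\mathcal A$ is a nonempty coset of $N$. By right exactness, its image in $A_b$ is the entire preimage of the class of $\sigma$ in $L_b/S_b\tau$.

If $\ell_b(\tau)\le1$, this preimage contains a nonzero scalar multiple of a generator of the algebra $A_b$. Such an element has $\ell_b(\delta a)=0$.

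If $\ell_b(\tau)=2$, then $A_b=k^d$. The preimage is obtained by prescribing nonzero values for two differences $a_i-a_j$. At most one further difference lies in the span of these two. So a general element of the preimage has $\ell_b(\delta a)\le1$. This proves (1).

For (2), let $T=\Sigma\cup\{b:\ell_b(\tau)\geq1\}$. Then $\dim T\le1$ and $T\cap\Lambda$ is finite. For $b\notin T$, the coset $\mathcal A$ maps onto $A_b$. By (6.1.1), the condition $\ell_b(\delta a)\ge j$ then has codimension $\geq j$ for $j=1,2$. For $b\in T$, part (1) shows that $\ell_b(\delta a)\ge2$ has codimension $\ge1$. Now apply (2.1.2) on $B\setminus T$, $\Lambda\setminus T$, $T$ and $T\cap\Lambda$. ∎

### 6.2. Two facts about matrices

The first lemma is a conductor square argument, of the kind used for $SK_1$ of singular curves in [Kru]. The second is a standard consequence of patching and cancellation.

**Lemma 6.2.1.** *Let $\operatorname{Spec}O$ be the zero scheme of a $\Lambda$-good section, and assume that it is a smooth curve over $B\setminus\Lambda$. Let $\bar R\subset O$ be the image of $R$. If $\alpha\in SL_2(\bar R)$ has trivial class in $K_1(O)$, then it has trivial class in $K_1(\bar R)$.*

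*Proof.* Each fibre $O_b$ is $0$, $k$ or $k^2$, since length two occurs only where $Y$ is étale over $B$. Hence $\Omega_{O/\bar R}=0$.

The module $O/\bar R$ is supported at the finitely many points where the length is two, and these lie outside $\Lambda$. Let $J$ be the conductor of $\bar R\subset O$. Then $\bar R/J$ is Artinian. By the smoothness assumption, $O/J$ is a finite product of rings $k[\epsilon]/\epsilon^n$. Thus $K_2(O/J)=0$ by (2.1.1)(d), and $K_1(O,J)\to K_1(O)$ is injective. By (2.1.1)(e), $K_1(\bar R,J)\to K_1(O,J)$ is an isomorphism.

A matrix of determinant one over an Artinian ring is elementary. So $[\alpha]\in K_1(\bar R)$ lifts to $K_1(\bar R,J)$. The lift maps to zero in $K_1(O)$, and is therefore zero. ∎

**Lemma 6.2.2.** *Let $\bar R$ be a quotient of $R$. Every $\alpha\in GL_2(\bar R)$ with trivial class in $K_1(\bar R)$ lifts to $GL_2(R)$.*

*Proof.* The ring $R\times_{\bar R}R$ is reduced and finite over $R$, so it is an affine algebra of dimension two. Glue two copies of $R^2$ by $\alpha$. This gives a projective module of rank two over that ring, which is stably free by the Mayer–Vietoris sequence [Mi, §§2–3]. It is free by (2.1.1)(a). A basis gives $M_1,M_2\in GL_2(R)$ with $\alpha\bar M_1=\bar M_2$. Then $M_2M_1^{-1}$ lifts $\alpha$. ∎

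### 6.3. The construction

Let $\sigma,\tau$ generate $L$. By (6.1.3), after adding a multiple of $\sigma$ to $\tau$, we may assume that $\tau$ is $\Lambda_0$-good. Define $\mathcal A$ and $N$ as in (6.1.4).

*Step 1. A pencil of functions.* Choose $g_1\in\mathcal A$ as in (6.1.4)(2). By the Chinese remainder theorem, we can choose $g_2\in N$ satisfying the following conditions at finitely many distinct points.

- At each point with $\ell_b(\delta g_1)\ge2$, we have $\ell_b(\delta g_1+\delta g_2)\le1$.
- At one point of each one-dimensional component of $\{b:\ell_b(\delta g_1)\ge1\}$, we have $\ell_b(\delta g_1+\delta g_2)=0$.
- At one point $b_0$, we have $\ell_{b_0}(p_1\delta g_1+p_2\delta g_2)\le1$ for every nonzero $(p_1,p_2)\in k^2$.

The first two conditions are possible by (6.1.4)(1), where for the second we choose points with $\ell_b(\tau)\le1$. For the third, take $b_0\notin\Lambda_0$ with $\ell_{b_0}(\tau)=\ell_{b_0}(\delta g_1)=0$. On the fibre over $b_0$, the function $g_1$ takes distinct values $x_i$, while the values $y_i$ of $g_2$ can be prescribed freely. Choose them so that the slopes $(y_i-y_j)/(x_i-x_j)$ are pairwise distinct.

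By the first two conditions, the pair $(\delta g_1,\delta g_2)$ satisfies the hypotheses of (6.1.3). Since $g_2\in N$, we have
$$\delta g_2=z\tau\qquad\text{for some }z\in S. \tag{6.3.1}$$

*Step 2. One curve for all members of the pencil.* Let $\Lambda_1$ be the set of $b$ such that $\ell_b(p_1\delta g_1+p_2\delta g_2)\ge2$ for some $[p_1:p_2]\in\mathbb P^1$. It is closed, because $\mathbb P^1$ is proper, and it does not contain $b_0$.

On $B\times\mathbb P^1$, let $\mathcal Q$ be the cokernel of the map
$$(A\otimes_R\mathcal O)\oplus(S\otimes_R\mathcal O(-1))\longrightarrow L\otimes_R\mathcal O$$
given by $\delta$ and by $p_1\delta g_1+p_2\delta g_2$. By the first assertion of (6.1.1), $\mathcal Q$ is supported over $\Lambda_1$. Choose a nonzero $\gamma\in R$ which vanishes on $\Lambda_0\cup\Lambda_1$ and annihilates $\mathcal Q$. Put $\Lambda=\{\gamma=0\}$.

A unimodular row $(p_1,p_2)\in R^2$ defines a section of $B\times\mathbb P^1\to B$. Pulling back $\mathcal Q$ along this section, we obtain
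$$\gamma L\subset\delta(A)+S\,\delta(p_1g_1+p_2g_2)\qquad\text{for every unimodular }(p_1,p_2)\in R^2. \tag{6.3.2}$$
The element $\gamma$ does not depend on the row, which will be chosen in Step 4.

*Step 3. A new generating pair.* By (6.1.3), choose $t\in S$ such that
$$\sigma'=\delta g_1+t\,\delta g_2$$
is $\Lambda$-good. Since $\sigma'\equiv\sigma\bmod S\tau$, the sections $\sigma',\tau$ generate $L$.

Apply (6.1.4) with $\sigma'$ as the good section. We obtain $g_3\in A$ such that $\delta g_3\equiv\tau\bmod S\sigma'$ and $\delta g_3$ satisfies (6.1.2)(i) and (ii) for $\Lambda$.

The sections $\delta g_3$ and $\gamma\sigma'$ generate $L$ outside $\Lambda$. On $\Lambda$ we have $\ell_b(\delta g_3)\le1$, with equality at only finitely many points. So (6.1.3) applies to this pair. It gives $h\in S$ such that
$$\tau'=\delta g_3+\gamma h\sigma' \tag{6.3.3}$$
is $\Lambda$-good. We have $\tau'=\tau-c\sigma'$ for some $c\in S$, so $\sigma',\tau'$ generate $L$.

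At a zero of $\tau'$ lying over $B\setminus\Lambda$, the surface $Y$ is smooth and $\gamma\sigma'\ne0$. By the last assertion of (6.1.3), the zero scheme $\operatorname{Spec}O$ of $\tau'$ is a smooth curve there. Thus it satisfies the assumptions of (6.2.1).

*Step 4. The first generator.* The $O$-module $L/S\tau'$ is free with basis $\sigma'$. Let $y\in O$ be the image of $zc$. By (6.3.1) and the definition of $\sigma'$,
$$\delta g_1\equiv(1-ty)\sigma',\qquad \delta g_2\equiv y\sigma'\pmod{S\tau'}.$$
We claim that the map
$$R^2\longrightarrow O,\qquad (p_1,p_2)\longmapsto p_1(1-ty)+p_2y$$
is surjective. It suffices to check this on fibres. If $\ell_b(\tau')=1$, it holds because $1-ty$ and $y$ generate the unit ideal. If $\ell_b(\tau')=2$, then $b\notin\Lambda_1$. No nonzero scalar combination of $\delta g_1,\delta g_2$ can then vanish in the length two quotient $L_b/S_b\tau'$. So $k^2\to O_b$ is injective, and hence bijective. This proves the claim.

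Let $\bar R\subset O$ be the image of $R$. By the claim, there are $\bar p_1,\bar p_2\in\bar R$ with
$$\bar p_1(1-ty)+\bar p_2y=1. \tag{6.3.4}$$
The row $(\bar p_1,\bar p_2)$ is unimodular over $O$. Since $O$ is integral over $\bar R$, it is unimodular over $\bar R$. Choose $\alpha\in SL_2(\bar R)$ with this first row. Over $O$ consider
$$M=\begin{pmatrix}1&-t\\0&1\end{pmatrix}\begin{pmatrix}1&0\\y&1\end{pmatrix}=\begin{pmatrix}1-ty&-t\\y&1\end{pmatrix}.$$
By (6.3.4), the matrix $\alpha M$ has upper left entry one. It has determinant one, so it is a product of elementary matrices. Hence $[\alpha]=0$ in $K_1(O)$.

By (6.2.1) and (6.2.2), $\alpha$ lifts to $GL_2(R)$. The first row $(p_1,p_2)$ of a lift is unimodular over $R$. Put
$$f=p_1g_1+p_2g_2 .$$
By (6.3.4), $\delta f\equiv\sigma'\bmod S\tau'$. Therefore $\delta f$ and $\tau'$ generate $L$.

*Step 5. The second generator.* By (6.3.3) and (6.3.2),
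$$\tau'\in\delta(A)+\gamma L\subset\delta(A)+S\,\delta f .$$
So there is $f'\in A$ with $\delta f'\equiv\tau'\bmod S\,\delta f$. Then $\delta f$ and $\delta f'$ generate $L$. By (4.2.1), $A=R[f,f']$. ∎
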